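\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{constants}[thm]{Constants}
\numberwithin{equation}{section}

\newcommand{\gp}[2]{\langle #1,#2\rangle}
\newcommand{\av}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Statistical hyperbolicity of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated acylindrically hyperbolic group is statistically hyperbolic for every finite generating set. In fact, the average distance between two points on the sphere of radius $n$ equals $2n$ minus a periodic function of $n$, up to an exponentially small error. Along the way we prove that every Cayley graph of such a group has purely exponential growth. We also treat certain direct products and extensions.
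\end{abstract}

\maketitle

\section{Introduction}

Duchin, Leli\`evre and Mooney \cite{DLM} proposed to detect negative curvature in a group by averaging distances over large spheres. Let $S$ be a finite generating set of an infinite group $G$, with $1\notin S=S^{-1}$. Write $d$ for the word metric, $|g|=d(1,g)$, and $S_n$, $B_n$ for the sphere and the closed ball of radius $n$ about $1$.

\begin{defn}
Put
$$
\av_n(G,S)=\frac1{|S_n|^2}\sum_{x,y\in S_n}d(x,y).
$$
The pair $(G,S)$ is \textit{statistically hyperbolic} if $\av_n(G,S)/n\to2$ as $n\to\infty$.
\end{defn}

Free abelian groups and the integer Heisenberg group never have this property \cite{DLM,DM}. It is known to hold for
\begin{enumerate}
\item non-elementary hyperbolic groups, with any finite generating set \cite{DLM};
\item non-elementary relatively hyperbolic groups, with any finite generating set, by Osborne and Yang \cite{OY};
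\item non-elementary groups whose Cayley graph with respect to $S$ has a strongly contracting element, by Han and Yang \cite{HY}.
\end{enumerate}
There are also versions for Teichm\"uller space \cite{DDM} and for other proper actions with contracting elements \cite{HY}.

The hypothesis in (3) is a condition on $S$, and it is hard to verify. For example, a pseudo-Anosov element need not be strongly contracting in a word metric \cite{RV}. Han and Yang left open whether directly indecomposable right-angled Artin groups are statistically hyperbolic for every generating set. They also asked to what extent statistical hyperbolicity for every generating set characterizes relatively hyperbolic groups.

All the groups in (1)--(3) are \textit{acylindrically hyperbolic} in the sense of Osin \cite{Osin}. So are mapping class groups of closed surfaces of genus at least two, $\mathrm{Out}(F_n)$ for $n\ge2$, and non-cyclic directly indecomposable right-angled Artin groups. Our main result covers this whole class and determines $\av_n$ up to an exponentially small term.

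\begin{thm}\label{mainthm}
A finitely generated acylindrically hyperbolic group $G$ is statistically hyperbolic for every finite generating set $S$. More precisely, there exist $0<\theta<1$ and a periodic function $\kappa:\mathbb N\to(0,\infty)$ such that
$$
\av_n(G,S)=2n-\kappa(n)+O(\theta^n).
$$
\end{thm}

The results of \cite{OY,HY} give $\av_n=2n-o(n)$, so the second assertion strengthens them even for relatively hyperbolic groups. One cannot replace $\kappa$ by a constant (Example \ref{period}). Since the mapping class groups above are not relatively hyperbolic \cite{BDM}, the characterization considered by Han and Yang fails.

The bound $\av_n=2n-O(1)$ comes from the following deviation inequality.

\begin{thm}\label{deviation}
For $G,S$ as in Theorem \ref{mainthm} there exist $C,\varepsilon>0$ with the following property. For all $m,n,t\ge0$, the proportion of pairs $(x,y)\in S_m\times S_n$ joined by a geodesic that misses $B_t$ is at most $Ce^{-\varepsilon t}$.
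\end{thm}

Let $\nu=\nu_{G,S}=\lim\frac1n\log|B_n|$ be the growth rate. The proofs of (1)--(3) all rely on \textit{purely exponential growth}, that is, on the estimate $|S_n|\asymp e^{\nu n}$, obtained in those settings in \cite{Coor,YangPS,YangSCC}. For acylindrically hyperbolic groups this estimate is recorded as unknown by Ding and Yang \cite{DY2}. In \cite{DY1} they prove it for mapping class groups up to a polynomial factor, and ask whether the factor can be removed. We prove it in general, in a sharper form.

\begin{thm}\label{growth}
For $G,S$ as in Theorem \ref{mainthm}, the growth is purely exponential. Moreover, the series $\sum|S_n|z^n$ extends meromorphically to a disc of radius greater than $e^{-\nu}$, and there exist $0<\theta<1$ and a periodic function $a:\mathbb N\to[1,\infty)$ such that
$$
|S_n|=\bigl(a(n)+O(\theta^n)\bigr)e^{\nu n}.
$$
\end{thm}

Ding and Yang \cite{DY2} show that the conjugacy growth series of an acylindrically hyperbolic group is transcendental whenever the growth is purely exponential. Theorem \ref{growth} makes their result unconditional, which gives the transcendence conjectured in \cite{AC}.

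Let us describe the ingredients of the proofs and where they come from. A form of Yang's extension lemma \cite{YangSCC} yields a differential inequality for a Poincar\'e series in two variables. Integrating it and using submultiplicativity gives purely exponential growth. This pair of steps is borrowed from the theory of self-avoiding walks; see \cite{MaSl} and especially \cite[Section 3]{Hut}. Next we need to know that elements with small displacement in the hyperbolic space are exponentially rare. This is a theorem of Ding and Yang \cite{DY2}, which followed Choi's work on genericity \cite{Choi}. We give a short new proof of it. We return to the word metric by a divergence argument of the kind used by Sisto \cite{Sisto} and, for random walks, by Mathieu and Sisto \cite{MS}. Finally, the exact asymptotics come from a renewal decomposition of geodesic words. It combines Cannon's finite types \cite{Cannon} with regeneration times in the style of Sznitman and Zerner \cite{SZ}; compare \cite{HMM} for random walks on surface groups.

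Our last theorem extends the results of \cite{OY} on direct products. A generating set of $G\times H$ is \textit{split} if it has the form $S_G\cup S_H$ with $S_G\subset G$ and $S_H\subset H$.

\begin{thm}\label{product}
Let $G$ be a finitely generated acylindrically hyperbolic group.
\begin{enumerate}
\item If $S$ is a finite split generating set of $G\times H$ and $\nu_{G,S_G}>\nu_{H,S_H}$, then $\av_n(G\times H,S)=2n-O(1)$.
\item If $1\to N\to\Gamma\to G\to1$ is exact and $S$ is any finite generating set of $\Gamma$, then $\av_n(\Gamma,S)=2n-O(1+\log|N\cap B_{2n}|)$.
\end{enumerate}
\end{thm}

In particular, the restriction to split generating sets in the corollary of \cite{OY} is unnecessary.

\begin{cor}\label{productcor}
The following groups are statistically hyperbolic for every finite generating set: direct products of a finitely generated acylindrically hyperbolic group with a finitely generated group of subexponential growth, and braid groups on at least three strands.
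\end{cor}

Section \ref{sec:prelim} contains the geometric lemmas. In Section \ref{sec:growth} we prove purely exponential growth, and in Section \ref{sec:dev} we prove Theorem \ref{deviation}, which already implies statistical hyperbolicity. Section \ref{sec:main} completes the proofs of Theorems \ref{mainthm} and \ref{growth}. Section \ref{sec:prod} deals with products and extensions.

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:prod}, we fix $G$ and $S$ as in Theorem \ref{mainthm}. The letter $C$ denotes a constant that may change from line to line. A word $v$ over $S$ also stands for the element it represents, and $v(j)$ is its prefix of length $j$. Thus $v$ defines a path $v(0),v(1),\dots$ from $1$ in the Cayley graph.

\subsection{Acylindrical actions}
An isometric action of $G$ on a metric space $(X,\rho)$ is \textit{acylindrical} if for every $\epsilon>0$ there are $R,N$ such that, whenever $\rho(\xi,\eta)\ge R$, at most $N$ elements of $G$ move both $\xi$ and $\eta$ by at most $\epsilon$. By definition, $G$ has a non-elementary acylindrical action on a geodesic hyperbolic space $X$. By \cite[Theorem 1.1]{Osin}, such an action has infinitely many loxodromic elements with pairwise disjoint fixed sets at infinity. In particular, $G$ contains a non-abelian free subgroup and $\nu>0$.

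Fix $o\in X$ and rescale $\rho$ so that $\rho(o,so)\le1$ for $s\in S$. Let $\gp\xi\eta_\omega=\frac12(\rho(\omega,\xi)+\rho(\omega,\eta)-\rho(\xi,\eta))$. Choose $\delta\ge1$ such that for all points of $X$:
\begin{enumerate}
\item[(H1)] $\gp\xi\eta_\omega\ge\min\{\gp\xi{\xi'}_\omega,\gp{\xi'}\eta_\omega\}-\delta$;
\item[(H2)] points of $[\omega,\xi]$ and $[\omega,\eta]$ at the same distance $t\le\gp\xi\eta_\omega$ from $\omega$ are at most $\delta$ apart.
\end{enumerate}
By (H2), $\rho(\omega,[\xi,\eta])\le\gp\xi\eta_\omega+\delta$.

For $g,h\in G$ we write $\|g\|=\rho(o,go)$ and $\gp gh=\gp{go}{ho}_o$. The function $g\mapsto\gp gh$ is $1$-Lipschitz for $d$, and
\begin{equation}\label{basic}
\|gh\|=\|g\|+\|h\|-2\gp{g^{-1}}h,\qquad \|g\|-d(g,h)\le\gp gh\le\|g\|\le|g|.
\end{equation}
We often use (H1) in the form
\begin{equation}\label{transfer}
\gp gk\le m\ \text{ and }\ \gp gh>m+\delta\quad\Longrightarrow\quad\gp hk\le m+\delta.
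\end{equation}

\begin{lem}\label{count}
For every $\epsilon>0$ there are $R(\epsilon),N(\epsilon)$ with the following property. If $\rho(\xi,\eta)\ge R(\epsilon)$ and $\gamma$ is a geodesic of length $\ell$ in $X$, then at most $N(\epsilon)(\ell+1)$ elements $g\in G$ send both $\xi$ and $\eta$ within $\epsilon$ of $\gamma$.
\end{lem}
\begin{proof}
For such $g$, choose $\gamma(s_g)$ and $\gamma(t_g)$ within $\epsilon$ of $g\xi$ and $g\eta$. Then $|t_g-s_g|$ differs from $\rho(\xi,\eta)$ by at most $2\epsilon$. Sort the elements $g$ into at most $2(\ell+1)$ classes according to $\lfloor s_g\rfloor$ and to whether $t_g\ge s_g$. If $g,h$ are in one class, then $h^{-1}g$ moves $\xi$ and $\eta$ by at most $6\epsilon+1$. Acylindricity bounds the size of each class.
\end{proof}

The next lemma is a version of the extension lemma of \cite{YangSCC}.

\begin{lem}\label{extension}
There exist a finite set $F\subset G$, a constant $N_0$ and a map $\Phi:G\times G\to G$ such that $\Phi(g,h)\in gFh$ for all $g,h$, and $|\Phi^{-1}(w)|\le N_0(\|w\|+1)$ for all $w$.
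\end{lem}
\begin{proof}
Take loxodromic elements $f_1,f_2,f_3$ with disjoint fixed sets. There is $b>0$ with $\gp{f_i^m}{f_j^m}\le b-\delta$ for all $i\ne j$ and $m\in\mathbb Z$. Put $\epsilon=b+2\delta$ and $F=\{f_1^m,f_2^m,f_3^m\}$, where $m$ is so large that $\|f\|>\max\{2b+\delta,R(\epsilon)\}$ for $f\in F$.

Let $g,h\in G$. By (H1), at most one $f\in F$ has $\gp{g^{-1}}f>b$, and at most one has $\gp{f^{-1}}h>b$. Choose $f$ with neither property and set $w=\Phi(g,h)=gfh$. Since $\gp f{fh}=\|f\|-\gp{f^{-1}}h>b+\delta$, we get $\gp{g^{-1}}{fh}\le b+\delta$ from \eqref{transfer}. Hence $go$ is within $\epsilon$ of $[o,wo]$. By symmetry, so is $gfo$. Given $w$ and $f$, Lemma \ref{count} leaves at most $N(\epsilon)(\|w\|+1)$ choices for $g$, and $g$ determines $h$.
\end{proof}

\subsection{Crossing paths}
Let $h\in G$ and $0\le a<b$. A path in the Cayley graph \textit{crosses $[a,b]$ towards $h$} if it has a vertex $g$ with $\gp gh\le a$ and a vertex $g'$ with $\gp{g'}h\ge b$. Two paths that both do this quickly must come close in the word metric; compare \cite{Sisto,MS}.

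\begin{lem}\label{crossing}
There exist $W\ge1$ and, for each $L\ge1$, a constant $K(L)$ with the following property. Suppose that $b-a\ge W$, and that two paths $\sigma,\sigma'$ of length at most $L(b-a)$ cross $[a,b]$ towards $h$. Then there are vertices $u\in\sigma$ and $v\in\sigma'$ with $d(u,v)\le K(L)$ and $|u|,|v|\ge a$.
\end{lem}
\begin{proof}
Let $\gamma=[o,ho]$ be parametrized by length from $o$. We first note that for $g,g'\in G$,
\begin{equation}\label{pass}
\gp gh+\delta<t\le\gp{g'}h\quad\Longrightarrow\quad\rho(\gamma(t),[go,g'o])\le2\delta.
\end{equation}
Indeed, $\gp g{g'}<t$ by \eqref{transfer}. So by (H2), the point of $[o,g'o]$ at distance $t$ from $o$ is within $\delta$ of both $\gamma(t)$ and $[go,g'o]$.

Put $W=R(4\delta+1)+5\delta+4$ and $m=\lfloor(b-a)/W\rfloor$, so that $b-a\le2Wm$. After passing to subpaths and reversing them if needed, both paths start where $\gp\cdot h\le a$ and end where $\gp\cdot h\ge b$. For $0\le i\le m$, let $u_i$ and $v_i$ be the first vertices of $\sigma$ and $\sigma'$ at which $\gp\cdot h\ge a+iW$. At these vertices $\gp\cdot h\le a+iW+1$. The total length of the two paths is at most $4LWm$. Hence for some $i<m$ both $w=u_i^{-1}u_{i+1}$ and $w'=v_i^{-1}v_{i+1}$ lie in $B_{4LW}$. Put $u=u_i$ and $v=v_i$. Then $|u|,|v|\ge a$ by \eqref{basic}.

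Fix once and for all a geodesic $\gamma_g=[o,go]$ for each $g\in G$. By \eqref{pass}, the points $\gamma(a+iW+\delta+2)$ and $\gamma(a+(i+1)W)$ are within $2\delta$ of both $u\gamma_w$ and $v\gamma_{w'}$. So there are points $\xi,\eta\in\gamma_{w'}$, at integer distances from $o$, such that $\rho(\xi,\eta)\ge R(4\delta+1)$ and $u^{-1}v$ sends $\xi,\eta$ within $4\delta+1$ of $\gamma_w$. For a given $L$ there are only finitely many possible quadruples $(w,w',\xi,\eta)$. By Lemma \ref{count}, $u^{-1}v$ lies in a finite set depending only on $L$.
\end{proof}

\section{Exponential growth of spheres}\label{sec:growth}

\subsection{A differential inequality}
The following estimate takes the place of the convergence of parabolic Poincar\'e series in \cite{OY}.

\begin{lem}\label{series}
There exists $C_0\ge1$ such that for all $0<t\le1$,
$$
\sum_{g\in G}e^{-\nu|g|-t\|g\|}\le\frac{C_0}t.
$$
\end{lem}
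\begin{proof}
Fix $s\in(\nu,\nu+1]$ and let $Q(t)=\sum_ge^{-s|g|-t\|g\|}$ for $0\le t\le1$. Since $s>\nu$ and $\|g\|\le|g|$, this series and its derivative converge uniformly. Let $\ell=\max_{f\in F}|f|$. If $w=\Phi(g,h)$, then $|w|\le|g|+|h|+\ell$ and $\|w\|\le\|g\|+\|h\|+\ell$. So Lemma \ref{extension} gives
$$
Q(t)^2\le\Lambda\sum_{w\in G}(1+\|w\|)e^{-s|w|-t\|w\|}=\Lambda\bigl(Q(t)-Q'(t)\bigr),
$$
where $\Lambda=N_0e^{(\nu+2)\ell}$ does not depend on $s$. Therefore
$$
\Bigl(\frac{e^t}{Q(t)}\Bigr)'=e^t\,\frac{Q(t)-Q'(t)}{Q(t)^2}\ge\frac1\Lambda.
$$
Integrating from $0$ to $t$ gives $Q(t)\le e\Lambda/t$. Now let $s$ decrease to $\nu$.
\end{proof}

\begin{cor}\label{peg}
For all $n\ge0$ we have $e^{\nu n}\le|S_n|\le(eC_0)^2e^{\nu n}$. Consequently $|B_n|\le Ce^{\nu n}$.
\end{cor}
\begin{proof}
The sequence $a_n=|S_n|e^{-\nu n}$ is submultiplicative, so $a_n\ge1$ by Fekete's lemma. Let $n\ge1$. Lemma \ref{series} with $t=1/n$ gives $\sum_{k=0}^na_k\le eC_0n$. For $0\le k\le n$ we have
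$$
\sqrt{a_n}\le\sqrt{a_ka_{n-k}}\le\tfrac12(a_k+a_{n-k}).
$$
Averaging over $k$ gives $\sqrt{a_n}\le eC_0$.
\end{proof}

\subsection{Elements of small displacement}
We first show that few elements point in a prescribed direction.

\begin{lem}\label{shadow}
For every $L\ge1$ there is $C_L$ such that for all $h\in G$, $r>0$ and $n\le Lr$,
$$
|\{g\in S_n:\gp gh\ge r\}|\le C_Le^{\nu(n-r/4)}.
$$
\end{lem}
\begin{proof}
By Corollary \ref{peg} we may assume that $r\ge2W$. Suppose that $g_0,g$ belong to the set. Geodesics $[1,g_0]$ and $[1,g]$ in the Cayley graph cross $[r/2,r]$ towards $h$. By Lemma \ref{crossing}, some $v\in[1,g]$ with $|v|\ge r/2$ is within $K=K(2L)$ of $[1,g_0]$. So $g$ is within $K+n-r/2$ of one of the $n+1$ vertices of $[1,g_0]$. Keeping $[1,g_0]$ fixed, we see that the set has at most $C(Lr+1)e^{\nu(K+n-r/2)}$ elements.
\end{proof}

The next statement is the growth gap of Ding and Yang \cite{DY2}, in the form that we need.

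\begin{lem}\label{gap}
There exist $0<c<1/2$ and $C_1\ge(eC_0)^2$ such that for all $n\ge0$ and $\Delta\ge0$,
$$
|\{g\in S_n:\|g\|\le2cn+\Delta\}|\le C_1e^{\Delta}e^{(\nu-c)n}.
$$
\end{lem}
\begin{proof}
Put $L=4e^4C_0$. Let $M\ge L$ be a large integer and $t=L/M$. By Lemma \ref{series}, there is an integer $N\in(M,2M]$ with
$$
\sum_{g\in S_N}e^{-\nu N-t\|g\|}\le\frac{C_0}{tM}=\frac1{4e^4}.
$$
Let $h\in G$ and $r=2/t$, so that $N\le Lr$. If $g\in S_N$ and $\gp{h^{-1}}g<r$, then $e^{-t(\|hg\|-\|h\|)}\le e^4e^{-t\|g\|}$ by \eqref{basic}. For the other $g\in S_N$ we use the bound $e^{-t(\|hg\|-\|h\|)}\le e^{tN}\le e^{2L}$ and Lemma \ref{shadow}. This gives
$$
\sum_{g\in S_N}e^{-\nu N-t(\|hg\|-\|h\|)}\le\frac14+C_Le^{2L}e^{-\nu M/(2L)}.
$$
Fix $M$ so large that the right side is at most $1/2$.

Let $Z_n=\sum_{g\in S_n}e^{-\nu n-t\|g\|}$. Since $S_{n+N}\subset S_nS_N$, we obtain $Z_{n+N}\le Z_n/2$. Hence $Z_n\le Ce^{-3cn}$ with $c=(\log2)/(3N)$. As $t\le1$, the set in the statement has at most $e^{2cn+\Delta}e^{\nu n}Z_n$ elements.
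\end{proof}

\section{Proof of Theorem \ref{deviation}}\label{sec:dev}

We first control geodesics between words that move away from $o$ at a linear rate, and then show that most words do so.

\begin{constants}
Let $c$ be given by Lemma \ref{gap}, and $W,K(\cdot)$ by Lemma \ref{crossing}. Put $J=\lceil\delta/c\rceil$ and $r_0=\max\{J+\delta,\,W,\,K(8/c)\}$.
\end{constants}

\subsection{Escaping words}
A word $v$, not necessarily geodesic, is \textit{$r$-escaping} if $\|v(j)\|\ge cj-r$ for every prefix $v(j)$.

\begin{lem}\label{converge}
If $r\ge r_0$ and $v$ is $r$-escaping, then $\gp{v(j)}v\ge cj-2r$ for all $j$.
\end{lem}
\begin{proof}
We prove $\gp{v(j)}v\ge cj-r-J-\delta$ by downward induction on $j$. If $v$ has length at most $j+J$, this follows from \eqref{basic}. Otherwise $\gp{v(j)}{v(j+J)}\ge cj-r-J$ by \eqref{basic}. Also $\gp{v(j+J)}v\ge cj-r-J$, by induction and $cJ\ge\delta$. Now apply (H1).
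\end{proof}

\begin{lem}\label{bottleneck}
There exists $A\ge1$ with the following property. If $r\ge r_0$ and $u,v$ are $r$-escaping words with $\gp uv\le r$, then every geodesic from $u$ to $v$ in the Cayley graph meets $B_{Ar}$.
\end{lem}
\begin{proof}
Let $\sigma$ be such a geodesic and $K=K(12/c)$. Let $i$ and $j$ be the least indices such that $u(i)$ and $v(j)$ are within $K$ of $\sigma$. Choose vertices $x,y\in\sigma$ within $K$ of $u(i),v(j)$ respectively. By symmetry we may assume $i\ge j$. Since $|x|\le i+K$, it suffices to prove that $ci/4<4r/c+K+W$. Suppose that this fails.

We have $\gp{v(j)}u\le4r/c$. This is clear if $j\le4r/c$. Otherwise $\gp{v(j)}v>2r\ge r+\delta$ by Lemma \ref{converge}, and \eqref{transfer} gives $\gp{v(j)}u\le r+\delta$. Using Lemma \ref{converge} again, we obtain
$$
\gp yu\le\frac{ci}4,\qquad\gp xu\ge ci-2r-K\ge\frac{ci}2,\qquad\gp{u(i-1)}u\ge\frac{ci}2.
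$$
So the segment of $\sigma$ between $x$ and $y$ and the path $u(0),\dots,u(i-1)$ both cross $[ci/4,ci/2]$ towards $u$. Their lengths are at most $i+j+2K\le3i$. By Lemma \ref{crossing}, one of $u(0),\dots,u(i-1)$ is within $K$ of $\sigma$. This contradicts the choice of $i$.
\end{proof}

The following lemma will be used in Section \ref{sec:main}.

\begin{lem}\label{align}
Let $r\ge r_0$. If $uv$ is a geodesic word and the words $u^{-1}$ and $v$ are $r$-escaping, then $\gp{u^{-1}}v\le4r$.
\end{lem}
\begin{proof}
Suppose that $m=\gp{u^{-1}}v>4r$. Let $u_1$ and $v_1$ be the prefixes of $u^{-1}$ and $v$ of length $\lceil(m+2r)/c\rceil\le2m/c$, taking the whole word if it is shorter. By Lemma \ref{converge} and \eqref{basic}, $\gp{u_1}{u^{-1}}\ge m$ and $\gp{v_1}v\ge m$. Then $\gp{u_1}v\ge m-\delta\ge3m/4$ by (H1). So the paths defined by $u_1$ and $v_1$ cross $[m/2,3m/4]$ towards $v$. By Lemma \ref{crossing} they contain vertices $g,g'$ with $|g|,|g'|\ge m/2$ and $d(g,g')\le K(8/c)\le r$. But $uv$ is geodesic, so $d(g,g')=|g|+|g'|\ge m$, a contradiction.
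\end{proof}

\subsection{Counting the exceptional pairs}
Represent each element by a fixed geodesic word, and let $r\ge r_0$. If $x\in S_n$ is not $r$-escaping, then $\|x(j)\|<cj$ for some $j>r/c$. By Lemma \ref{gap} and Corollary \ref{peg}, the number of such $x$ is at most
$$
\sum_{r/c<j\le n}C_1e^{(\nu-c)j}|S_{n-j}|\le Ce^{-r}|S_n|.
$$

Next fix $y\in G$, and suppose that $x\in S_n$ is $r$-escaping with $\gp xy\ge2r$. Put $j=\min\{n,\lceil4r/c\rceil\}\le5r/c$. Then $\gp{x(j)}y\ge r$. This is trivial if $j=n$, and follows from Lemma \ref{converge} and (H1) otherwise. By Lemma \ref{shadow}, the number of such $x$ is at most
$$
C_{5/c}\,e^{\nu(j-r/4)}|S_{n-j}|\le Ce^{-\nu r/4}|S_n|.
$$

Thus, outside a proportion $C(e^{-r}+e^{-\nu r/4})$ of the pairs $(x,y)\in S_m\times S_n$, both words are $r$-escaping and $\gp xy\le2r$. For these pairs, every geodesic from $x$ to $y$ meets $B_{2Ar}$ by Lemma \ref{bottleneck}. Taking $r=t/(2A)$ proves Theorem \ref{deviation} for $t\ge2Ar_0$. Smaller $t$ are covered by enlarging $C$. \qed

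\medskip
If a geodesic from $x$ to $y$ meets $B_t$, then $|x|+|y|-d(x,y)\le2t$. Summing over $t$, we obtain a constant $C$ such that for all $m,n$,
\begin{equation}\label{bounded}
\frac1{|S_m||S_n|}\sum_{x\in S_m,\,y\in S_n}\bigl(m+n-d(x,y)\bigr)\le C.
\end{equation}
In particular, $(G,S)$ is statistically hyperbolic.

\section{Proof of Theorems \ref{mainthm} and \ref{growth}}\label{sec:main}

We cut geodesic words into pieces that interact only through finitely many types. This gives a finite linear system for the growth series, from which we then calculate the sum $\sum d(x,y)$.

\begin{constants}\label{constants}
Let $r_0,A$ be as in Section \ref{sec:dev}, and $C_1$ as in Lemma \ref{gap}.
\begin{enumerate}
\item Fix $r\ge r_0$ so large that $(eC_1^2r^2)^{1/r}\le e^{c/20}$.
\item Put $R=15r/c$, and fix an integer $D\ge A(R+\delta)$ with $cD>R+2r+2\delta$.
\item Put $\Delta=2D/c$. Note that $\Delta\ge8r$.
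\end{enumerate}
\end{constants}

\subsection{Defining types}
Order $S$, and identify each element of $G$ with its lexicographically first geodesic word. The set $\cL$ of these words is closed under taking subwords. A word belongs to $\cL$ exactly when each nonempty suffix $w$ begins with the least $s\in S$ such that $|s^{-1}w|<|w|$.

A word $w\in\cL$ is \textit{slow} if $\|w\|<2c|w|-r$. Slow words have length greater than $r$. A word in $\cL$ is \textit{forward regular} if it has no slow prefix, and \textit{backward regular} if it has no slow suffix. Let $\cR$ be the set of forward regular words, including the empty word.

For $v\in G$, let $b_v(g)=d(g,v)-|v|$. The \textit{type} $\tau(v)$ is the restriction of $b_v$ to $B_D$. Since $|b_v(g)|\le|g|$, there are finitely many types.

\begin{lem}\label{types}
Let $u$ be backward regular, and let $v,v'\in\cR$ have the same type. If $uv\in\cL$, then $uv'\in\cL$, and $b_{uv}=b_{uv'}$ on $B_{c|u|/2}$.
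\end{lem}
\begin{proof}
Assume $v\ne v'$. The letter following $v(j)$ in $v$ is the least $s$ with $b_v(v(j)s)<b_v(v(j))$, and $v$ ends at $v(j)$ if there is no such $s$. Hence $v$ and $v'$ have a common prefix of length $D$. Lemma \ref{converge} and (H1) give
\begin{equation}\label{samedirection}
\gp v{v'}\ge cD-2r-\delta>R+\delta.
\end{equation}

Let $w$ be a suffix of $u$, let $g\in\cL$ satisfy $|g|\le1+c|w|/2$, and consider the word $q=w^{-1}g$. We claim that
\begin{equation}\label{samebusemann}
b_v(q)=b_{v'}(q).
\end{equation}
The word $q$ is $(r+2)$-escaping. Indeed, $w$ is backward regular, and for $i\le|g|$ we have
$$
\|w^{-1}g(i)\|\ge2c|w|-r-i\ge c(|w|+i)-r-2.
$$
Next, $\gp qv\le R$. If $c|w|\le7r$, this holds because $|q|\le2|w|+1\le R$. Otherwise $\gp{w^{-1}}q\ge\|w\|-|g|>5r\ge4r+\delta$, while $\gp{w^{-1}}v\le4r$ by Lemma \ref{align}. Then $\gp qv\le4r+\delta\le R$ by \eqref{transfer}.

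From \eqref{samedirection} and \eqref{transfer} we now get $\gp q{v'}\le R+\delta$. By Lemma \ref{bottleneck}, geodesics from $q$ to $v$ and to $v'$ meet $B_D$. So
$$
b_v(q)=\min_{h\in B_D}\bigl(d(q,h)+b_v(h)\bigr),
$$
and the same formula holds for $v'$. This proves \eqref{samebusemann}.

The inequality $|s^{-1}wv|<|wv|$ is equivalent to $b_v(w^{-1}s)<b_v(w^{-1})$. So \eqref{samebusemann} with $|g|\le1$ and the description of $\cL$ show that $uv'\in\cL$. Finally, $b_{uv}(g)=b_v(u^{-1}g)-|u|$, and likewise for $v'$. The last assertion is therefore \eqref{samebusemann} with $w=u$.
\end{proof}

Let $\Omega=\tau(\cR)$. A backward regular word $u$ is \textit{compatible} with $\beta\in\Omega$ if $uv\in\cL$ for one, and hence for every, $v\in\cR$ of type $\beta$.

A \textit{block} is a backward regular word $w$ with $\|w\|\ge2c|w|+\Delta$. A block satisfies $c|w|/2\ge D$. Hence, if it is compatible with $\beta$, the type $w\cdot\beta:=\tau(wv)$ is the same for all $v\in\cR$ of type $\beta$.

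\begin{lem}\label{concat}
Let $u$ be backward regular, $v\in\cR$ and $uv\in\cL$.
\begin{enumerate}
\item If $u$ is a block and $u\in\cR$, then $uv\in\cR$.
\item If $v$ is a block, then $uv$ is backward regular.
\end{enumerate}
\end{lem}
\begin{proof}
For a suffix $u'$ of $u$ and a prefix $v'$ of $v$, Lemma \ref{align} and \eqref{basic} give $\|u'v'\|\ge\|u'\|+\|v'\|-8r$. Neither $u'$ nor $v'$ is slow, and $\Delta\ge8r$. So $u'v'$ is not slow if one of $u',v'$ is a block. Take $u'=u$ for (1), and $v'=v$ for (2).
\end{proof}

\subsection{Decomposing words}
For $x\in\cL$, let $x[i,j]$ be the subword between times $i$ and $j$. Put $T'_0=0$, and define for $k\ge1$, as long as these times exist,
\begin{align*}
T_k&=\min\{T\ge T'_{k-1}:x(T)\text{ is a block}\},\\
T'_k&=\min\{T>T_k:x[T_k,T]\text{ is slow}\}.
\end{align*}
Whether one of these times equals $T$ depends only on $x(T)$. Call $x$ \textit{primitive} if $|x|=T_k$ for some $k$. Call $x$ \textit{unsplit} if the procedure stops because some $T_k$ does not exist. Let $\cP$ and $\cU$ be the sets of primitive and unsplit words. Every primitive word is a block.

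\begin{lem}\label{factor}
A word $x\in\cL\setminus\cU$ has exactly one factorization $x=wv$ with $w\in\cP$ and $v\in\cR$. A word in $\cU$ has none.
\end{lem}
\begin{proof}
A prefix $w$ of $x$ is primitive exactly when $|w|=T_k$ for some $k$. The rest of $x$ is then forward regular exactly when $T'_k$ does not exist. This happens for one $k$ if $x\notin\cU$, and for no $k$ if $x\in\cU$.
\end{proof}

The crucial point is that long pieces are rare.

\begin{lem}\label{crux}
For all $n$, we have $|(\cP\cup\cU)\cap S_n|\le Ce^{(\nu-c/20)n}$.
\end{lem}
\begin{proof}
Let $x\in\cP\cup\cU$ have length $n\ge10$. Let $n_0\le n$ be the largest integer with $\|x(n_0)\|<2cn_0+\Delta$. By Lemma \ref{gap} and Corollary \ref{peg}, the number of $x$ with $n_0\ge n/2$ is at most $Ce^{(\nu-c/2)n}$. So assume $n_0<n/2$.

Call an interval $[i,j]\subset[0,n]$ slow if $x[i,j]$ is slow. Every integer $T\in(n_0,n)$ lies in a slow interval. Indeed, either $T\in[T_k,T'_k]$ for some $k$, or $x(T)$ is not a block. In the second case $x(T)$ has a slow suffix, because $T>n_0$.

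Take a minimal family of slow intervals covering these integers, and order it by left endpoints. The intervals in even positions are pairwise disjoint, and so are those in odd positions. An interval of length $\ell\ge1$ contains at most $2\ell$ integers. Hence $x$ has a family of disjoint slow intervals of total length at least $(n/2-1)/4\ge n/10$. This family has at most $n/r$ members.

The number of possible families is at most
$$
\sum_{j\le2n/r}\binom{n+1}j\le r^{2n/r}\Bigl(1+\frac1r\Bigr)^{n+1}\le e\,(er^2)^{n/r}.
$$
Fix one family. Apply Lemma \ref{gap}, with additive constant $0$, to its intervals, and Corollary \ref{peg} to the gaps between them. This leaves at most $C_1^{2n/r+1}e^{(\nu-c/10)n}$ choices for $x$. The lemma follows from the choice of $r$ in Constants \ref{constants}.
\end{proof}

\subsection{Calculating the growth series}
For $\alpha,\beta\in\Omega$, define
$$
F_\alpha(z)=\sum_{\substack{v\in\cR\\ \tau(v)=\alpha}}z^{|v|},\qquad
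U_\alpha(z)=\sum_{\substack{v\in\cU\cap\cR\\ \tau(v)=\alpha}}z^{|v|},\qquad
M_{\alpha\beta}(z)=\sum_{\substack{w\in\cP\cap\cR\\ w\cdot\beta=\alpha}}z^{|w|}.
$$
The last sum is over words compatible with $\beta$. Let $P_\beta(z)$ be the sum of $z^{|w|}$ over all $w\in\cP$ compatible with $\beta$. Prefixes of words in $\cR$ lie in $\cR$. So Lemmas \ref{factor} and \ref{concat}(1) give, in matrix notation,
\begin{equation}\label{renewal}
F=U+MF,\qquad\sum_{n\ge0}|S_n|z^n=\sum_{x\in\cU}z^{|x|}+\sum_{\beta\in\Omega}P_\beta F_\beta.
\end{equation}
Put $z_0=e^{-\nu}$. By Lemma \ref{crux}, the series $U$, $M$, $P_\beta$ and $\sum_{x\in\cU}z^{|x|}$ converge for $|z|<z_0e^{c/20}$. Since $M(0)=0$, the determinant of $I-M$ is not identically zero. Thus $F=(I-M)^{-1}U$ and the growth series extend meromorphically to this disc. Their poles are zeros of $\det(I-M)$.

\begin{lem}\label{roots}
If $|\zeta|=1$ and $\det(I-M(z_0\zeta))=0$, then $\zeta$ is a root of unity.
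\end{lem}
\begin{proof}
For $0<z<z_0$, the vector $F(z)$ is finite and positive, and $M(z)F(z)\le F(z)$. So $M(z)$ has spectral radius at most $1$. By continuity, so does $M(z_0)$.

Reorder $\Omega$ so that $M(z_0)$ is block triangular, with each diagonal block irreducible or zero. Since $|M(z_0\zeta)|\le M(z_0)$ entrywise, $M(z_0\zeta)$ has the same shape. Some diagonal block $M'(z_0\zeta)$ has the eigenvalue $1$, and $M'(z_0)$ is then irreducible.

We use Wielandt's theorem \cite[Theorem 8.4.5]{HJ} in the following form. Suppose that $Y$ is a nonnegative irreducible matrix of spectral radius at most $1$, that $|Y'|\le Y$ entrywise, and that $Y'$ has the eigenvalue $1$. Then $Y'$ is conjugate to $Y$ by a diagonal matrix.

Choose a cycle of indices along which the entries of $M'(z_0)$ are positive, and let $H(z)$ be the product of the entries of $M'(z)$ along it. Diagonal conjugation preserves this product, so $H(z_0\zeta)=H(z_0)$. The series $H$ has nonnegative coefficients, is nonzero, and vanishes at $0$. Hence $\zeta^m=1$ for any $m\ge1$ such that $z^m$ occurs in $H$.
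\end{proof}

There are finitely many such $\zeta$. Choose $p\ge1$ with $\zeta^p=1$ for all of them. By Corollary \ref{peg}, each $F_\beta$ and the growth series are $O(1/(z_0-|z|))$ on $|z|<z_0$. So their poles on the circle $|z|=z_0$ are simple. After subtracting the principal parts at these poles, we are left with functions holomorphic on a disc of radius greater than $z_0$.

Let $f_\beta(n)$ be the coefficient of $z^n$ in $F_\beta$. We conclude that there are $p$-periodic functions $a_\beta,a$ and a constant $\theta_0<1$ with
\begin{equation}\label{asymptotic}
e^{-\nu n}f_\beta(n)=a_\beta(n)+O(\theta_0^n),\qquad e^{-\nu n}|S_n|=a(n)+O(\theta_0^n).
\end{equation}
Corollary \ref{peg} gives $a\ge1$. This proves Theorem \ref{growth}. \qed

\subsection{Calculating the sum $\sum d(x,y)$}
Let $\mu_m$ be the uniform probability measure on $S_m$.

\begin{lem}\label{local}
There is $\theta_1<1$ such that the distributions of $b_x|_{B_{cn/8}}$ under $\mu_n$ and under $\mu_{n+p}$ are at total variation distance $O(\theta_1^n)$.
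\end{lem}
\begin{proof}
Let $n\ge p$ and $m\in\{n,n+p\}$. Let $\cV$ be the set of words $u=w_0\cdots w_j\in\cL$, with $j\ge0$, such that
$$
w_0\in\cP,\qquad w_1,\dots,w_j\in\cP\cap\cR,\qquad|u|-|w_j|<n/4\le|u|\le n/2.
$$
These words are backward regular by Lemma \ref{concat}(2). For $u\in\cV$ and $\beta\in\Omega$ compatible with $u$, put
$$
S_m(u,\beta)=\{uv:v\in\cR,\ \tau(v)=\beta,\ |v|=m-|u|\}\subset S_m.
$$
By Lemma \ref{types}, the function $b_x|_{B_{cn/8}}$ is the same for all $x\in S_n(u,\beta)\cup S_{n+p}(u,\beta)$.

The sets $S_m(u,\beta)$ are pairwise disjoint. Indeed, if $x=uv$ is as above, then $w_i\cdots w_jv\in\cR$ for $1\le i\le j$, by Lemma \ref{concat}(1). So $x$ determines $w_0,w_1,\dots$ in turn, by Lemma \ref{factor}. The length condition determines $j$.

They also cover almost all of $S_m$. Repeated use of Lemma \ref{factor} writes any $x\in S_m$ as a product of primitive words followed by an unsplit word, where the remainder after each primitive factor lies in $\cR$. If all the factors are shorter than $n/4$, then $x$ belongs to some $S_m(u,\beta)$. Otherwise $x$ has a subword in $\cP\cup\cU$ of length at least $n/4$. By Lemma \ref{crux} and Corollary \ref{peg}, this event has probability at most $Cne^{-cn/80}$.

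Finally, $m-|u|\ge n/2$, so \eqref{asymptotic} gives
$$
\mu_m(S_m(u,\beta))=\frac{f_\beta(m-|u|)}{|S_m|}=e^{-\nu|u|}\Bigl(\frac{a_\beta(m-|u|)}{a(m)}+O(\theta_0^{n/2})\Bigr).
$$
The main term is the same for $m=n$ and $m=n+p$. Since $\sum_{u\in\cV}e^{-\nu|u|}\le Cn$, the errors add up to $O(n\theta_0^{n/2})$.
\end{proof}

We can now finish the proof of Theorem \ref{mainthm}. Put $\kappa_m=2m-\av_m(G,S)$ and
$$
\Psi_n(x,y)=-\min_{g\in B_{cn/8}}\bigl(b_x(g)+b_y(g)\bigr).
$$
Let $m\in\{n,n+p\}$ and $x,y\in S_m$. Then $0\le\Psi_n(x,y)\le2m-d(x,y)$, and the second inequality is an equality if some geodesic from $x$ to $y$ meets $B_{cn/8}$. By Theorem \ref{deviation}, the mean of $\Psi_n$ under $\mu_m\times\mu_m$ is $\kappa_m+O(ne^{-\varepsilon cn/8})$. By Lemma \ref{local}, the means for $m=n$ and $m=n+p$ differ by $O(n\theta_1^n)$. Hence
$$
\kappa_{n+p}-\kappa_n=O(\theta^n)
$$
for some $\theta<1$. Summing along residue classes modulo $p$ gives $\kappa_n=\kappa(n)+O(\theta^n)$ with $\kappa$ periodic.

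Two independent elements of $S_n$ have the same first letter with probability at least $1/|S|$, and then $d(x,y)\le2n-2$. So $\kappa\ge2/|S|>0$. \qed

\begin{example}\label{period}
Let $G=\mathbb Z_3*\mathbb Z_4$, and let $S$ consist of the five nontrivial elements of the factors. The elements of $S_n$ are the alternating words of length $n$. Such a word starts in $\mathbb Z_3$ with probability $1/2$ if $n$ is even, and $2/5$ if $n$ is odd.

If $x,y$ start in different factors, then $d(x,y)=2n$. Otherwise each letter of their common prefix contributes $2$ to $2n-d(x,y)$, and the first pair of different letters contributes $1$. Let $k_i$ be the limiting mean of $2n-d(x,y)$ given that both words start in $\mathbb Z_i$. Then
$$
k_3=\tfrac12+\tfrac12(2+k_4),\qquad k_4=\tfrac23+\tfrac13(2+k_3),
$$
so $k_3=13/5$ and $k_4=11/5$. Thus $\kappa(n)=(k_3+k_4)/4=150/125$ for even $n$, whereas $\kappa(n)=(4k_3+9k_4)/25=151/125$ for odd $n$.
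\end{example}

\section{Statistical hyperbolicity of direct products and extensions}\label{sec:prod}

We write $S_n(G)$ and $B_n(G)$ for spheres and balls when the group needs to be specified, and $\nu$ for the growth rate of $G$.

\begin{proof}[Proof of Theorem \ref{product}(1)]
As $S$ is split, the word metric on $G\times H$ is the sum of the word metrics on the factors. Let $x=(g,h)$ and $y=(g',h')$ be independent and uniform in $S_n(G\times H)$. By Corollary \ref{peg}, the probability that $|h|=k$ is at most
$$
\frac{|S_{n-k}(G)|\,|S_k(H)|}{|S_n(G)|}\le Ce^{-\nu k}|S_k(H)|.
$$
Since $\nu>\nu_{H,S_H}$, the mean of $|h|$ is bounded independently of $n$, and so is that of $|h'|$. Given $h$ and $h'$, the elements $g$ and $g'$ are independent and uniform on spheres of $G$. Now
$$
2n-d(x,y)\le\bigl(|g|+|g'|-d(g,g')\bigr)+|h|+|h'|,
$$
and the first term has bounded mean by \eqref{bounded}.
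\end{proof}

\begin{proof}[Proof of Theorem \ref{product}(2)]
Give $G$ the generating set formed by the nontrivial images of elements of $S$. The quotient map $\Gamma\to G$ does not increase distances. Every element of $S_n(G)$ lifts to $S_n(\Gamma)$, so $|S_n(\Gamma)|\ge e^{\nu n}$. Each fiber meets $S_n(\Gamma)$ in at most $\varphi(n)=|N\cap B_{2n}(\Gamma)|$ elements.

Suppose that $g,g'\in B_n(G)$ and $d(g,g')\le2n-t$. Then either $\min\{|g|,|g'|\}\le n-t/4$, or no geodesic from $g$ to $g'$ meets $B_{t/4}(G)$. By Corollary \ref{peg} and Theorem \ref{deviation}, there are at most $Ce^{2\nu n-\varepsilon't}$ such pairs, where $\varepsilon'=\min\{\nu,\varepsilon\}/4$. So the proportion of pairs $x,y\in S_n(\Gamma)$ with $2n-d(x,y)\ge t$ is at most
$$
\min\{1,\,C\varphi(n)^2e^{-\varepsilon't}\}.
$$
Integrating over $t\ge0$ gives $2n-\av_n(\Gamma,S)=O(1+\log\varphi(n))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{productcor}]
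The factor $H$ is a retract of $G\times H$, so it is undistorted. If $H$ has subexponential growth, then $\log|H\cap B_{2n}|=o(n)$ for every finite generating set of $G\times H$, and Theorem \ref{product}(2) applies.

The quotient of a braid group on at least three strands by its center is acylindrically hyperbolic \cite{CW}. The center is infinite cyclic. It is undistorted because the exponent sum homomorphism is nonzero on it. Theorem \ref{product}(2) therefore gives $\av_n=2n-O(\log n)$.
\end{proof}

\end{document}
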